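\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\h}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Gm}{{\Gamma}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\CP}{\mathrm{CP}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The mobility edge on Poisson Galton--Watson trees]{The mobility edge for the adjacency operator on Poisson Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the adjacency operator of the Galton--Watson tree with Poisson offspring of large mean $d$, the local limit of the Erd\H{o}s--R\'enyi graph $G(n,d/n)$. We prove that it has an Anderson transition, which takes place within distance $e^{-d}$ of two energies $\pm E_*$ with $E_*=d+1+O(1/d)$. Between these energies the spectrum is absolutely continuous, apart from the embedded eigenvalues caused by finite subtrees. Beyond them it is pure point with exponentially decaying eigenfunctions. The main tool is a Wegner estimate for purely geometric disorder.
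\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the spectral type of the adjacency operator on a Poisson Galton--Watson tree. The tree is the local limit of the Erd\H{o}s--R\'enyi graph with fixed mean degree $d$, and it determines the limiting spectral measures of that graph \cite{BLS}. The model has no potential, so all disorder comes from the geometry. Sparse random matrices of this kind have long been predicted to have a mobility edge, which separates extended states from localized ones. See \cite{FM,BM} and the discussion in \cite[Section~1.3]{AL}.

For random potentials on regular trees both phases are well studied. Localization was proven in \cite{AM,Ai}, and absolutely continuous spectrum at weak disorder in \cite{Kl,ASW,FHS}. Aizenman and Warzel \cite{AW1} found an essentially sharp criterion for delocalization, and Aggarwal and Lopatto \cite{AL} established mobility edges for large degree. The results on localization and on the phase boundary need a regular single site distribution.

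Less is known when the geometry varies. Keller, Lenz and Warzel \cite{KLW} proved stability of absolutely continuous spectrum on trees of finite cone type. Galton--Watson trees close to deterministic ones were treated in \cite{Ke,Bo}; for percolation on regular trees see also \cite{BO}. For the Poisson tree the density of states has a dense set of atoms \cite{CC,Sa}, and it has a continuous part if $d>1$ \cite{BSV}. The closest result to ours is due to Arras and Bordenave \cite{AB}, who showed for large $d$ that there is absolutely continuous spectrum on most of $(-2\sqrt d,2\sqrt d)$. Localization is known for the finite graph when $d$ grows with $n$ \cite{ADK}, and for its extreme eigenvectors \cite{HM}. To our knowledge, no interval of pure point spectrum was known for the infinite Poisson tree with any $d>1$.

In this work we determine the spectral type, for large $d$, at all energies outside two exponentially short intervals. The main obstacle is that the disorder is discrete, and the dense set of atoms rules out a Wegner estimate in the usual form. We find an event, independent of the energy and of probability close to one, on which such an estimate does hold.

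Several ideas are taken from earlier work. The transform $\EE e^{it\Gm}$ and its $L^2$ norms are those of Klein's method \cite{Kl}. Averaging with Cauchy distributions goes back to Lloyd \cite{Ll}. Stopping times were used to prove Fourier decay of stationary measures by Li \cite{Li}. That rare resonances delocalize as soon as the Green function fails to be summable is the discovery of \cite{AW1}; we give a short proof suited to our setting. For localization we use fractional moments \cite{AM,Ai} and the argument of Simon and Wolff \cite{SW}.

\subsection{The model}
Let $\T$ be the random tree with root $o$ in which every vertex has, independently, a Poisson number of children with mean $d$. We write $S_x$ for the set of children of $x$, $\T_x$ for the forward tree of $x$, and $|x|$ for the distance from $x$ to $o$. The adjacency operator
\[
(H\varphi)(x)=\sum_{y\sim x}\varphi(y)
\]
is almost surely essentially self-adjoint on the finitely supported functions \cite{BLS}. Its closure in $\ell^2(\T)$ is also denoted by $H$, and $\mu_x$ is the spectral measure of $\delta_x$.

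\subsection{Main results}

\begin{thm}\label{main}
There is $d_0$ such that for every $d\ge d_0$ there is a number $E_*=d+1+O(1/d)$ with the following properties. Put $E_\pm=E_*\pm e^{-d}$. Almost surely on the event that $\T$ is infinite:
\begin{itemize}
\item[(a)] $[-E_-,E_-]\subset\sigma_{\rm ac}(H)$, and this interval carries no singular continuous spectrum. The eigenspace of every nonzero eigenvalue in it is spanned by finitely supported functions.
\item[(b)] The spectrum in $\{|E|>E_+\}$ is pure point. The corresponding spectral subspace is spanned by eigenfunctions $\varphi$ with $\sum_xe^{c|x|}|\varphi(x)|<\infty$, where $c=c(d)>0$.
\end{itemize}
Moreover, every open interval in $\{|E|>E_+\}$ contains with positive probability an eigenvalue that has no finitely supported eigenfunction.
\end{thm}

\begin{Remark}
(a) The absolutely continuous spectrum reaches far beyond $[-2\sqrt d,2\sqrt d]$, where most of the density of states lies. The same happens for weak unbounded potentials on regular trees \cite{AW1}. Here vertices of very large degree play the role of the tails of the potential.

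(b) The eigenvalues in part (a) do occur, by \cite{CC,Sa}. The last assertion of the theorem shows that the point spectrum in part (b) is not only of this kind.

(c) We make no claim for $E_-<|E|\le E_+$. In particular, we do not show that the spectral type changes exactly once in this window. We have not tried to compute $d_0$.
\end{Remark}

Section~\ref{s:green} introduces the Green function and states the results about it from which Theorem~\ref{main} follows. These rest on four estimates, proven in Sections~\ref{s:wegner} to~\ref{s:fm}. Section~\ref{s:proof} contains the proof of the theorem. Throughout, $d$ is larger than an absolute constant. Since $H$ and $-H$ are unitarily equivalent by a change of signs, we may assume $E>0$ when convenient.

\section{The Green function in the two phases}\label{s:green}

\subsection{Basic properties of the Green function}
Let $\h$ be the upper half plane and $z=E+i\eta\in\h$. Put $G(x,y;z)=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$. Let $\Gm_x\in\h$ be the Green function of $\T_x$ at its root, and let $Y_x=-1/\Gm_x$. For a path $o=x_0,\dots,x_n=x$ the resolvent identity gives
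\begin{equation}\label{e:rec}
Y_x=z+\sum_{y\in S_x}\Gm_y,\qquad G(o,x;z)=(-1)^n\,\Gm_{x_0}\cdots\Gm_{x_n}.
\end{equation}
We use the following standard facts, see \cite{AW2}. The limit $\Gm_o(E+i0)$ exists and is finite and nonzero for almost every $E$. The absolutely continuous part of $\mu_o$ has density $\pi^{-1}\Im\Gm_o(E+i0)$, and the singular part is carried by the set where $\Im\Gm_o(E+i\eta)\to\infty$. For $0<s<1$ and a bounded interval $I$, Kolmogorov's inequality gives
\begin{equation}\label{e:kolm}
\int_I|G(x,y;E+i\eta)|^s\,dE\le C_{I,s},
\end{equation}
with a constant that does not depend on $\eta$, $x$, $y$ or the self-adjoint operator.

Deleting the edges of the path from $o$ to $x$ leaves trees $\tau_0,\dots,\tau_n$ rooted at $x_0,\dots,x_n$. Let $\T^0,\T^1,\dots$ be independent copies of $\T$. Mecke's formula for Poisson processes, applied $n$ times, shows that for $F\ge0$
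\begin{equation}\label{e:path}
\EE\sum_{|x|=n}F(\tau_0,\dots,\tau_n)=d^n\,\EE F(\T^0,\dots,\T^n).
\end{equation}
Reversing the order of the $\T^j$ exchanges the roles of $o$ and $x$. Hence a property of rooted trees that holds almost surely for $(\T,o)$ holds almost surely for all $(\T,x)$.

Let $U_j$ be the value of $Y$ at the root of $\T^j$. Let $J_{[j,k]}$ be the tridiagonal matrix with diagonal $U_j,\dots,U_k$ and off-diagonal entries $1$. Its determinant is $D_{[j,k]}$, with $D_\emptyset=1$ and $D_n=D_{[1,n]}$. By \eqref{e:rec}, the quantity $|G(o,x;z)|$ on the left of \eqref{e:path} corresponds to $|D_{[0,n]}|^{-1}$ on the right. For $j\le a\le a'\le k$ we have
\begin{equation}\label{e:cramer}
\big|J_{[j,k]}^{-1}(a,a')\big|=\Big|\frac{D_{[j,a-1]}D_{[a'+1,k]}}{D_{[j,k]}}\Big|,\qquad J_{[j,k]}^{-1}(a,a)=\frac1{U_a+w},
\end{equation}
where $\Im w\ge0$ and $w$ does not depend on $U_a$. We also use the transfer matrices
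\[
g_u=\begin{pmatrix}0&-1\\1&u\end{pmatrix},\qquad M_n=g_{U_1}\cdots g_{U_n}.
\]
They act as M\"obius maps, with $g_u(w)=-1/(u+w)$, and we write $\iota=g_0$. The second row of $M_n$ is $(D_{n-1},D_n)$, and for $n\ge2$ its first row is $-(D_{[2,n-1]},D_{[2,n]})$. The ratios $y_j=D_j/D_{j-1}$ satisfy $y_1=U_1$ and $y_j=U_j-1/y_{j-1}$. It follows that
\begin{equation}\label{e:large}
|y_j-U_j|\le1\quad\text{and}\quad\|M_n\|\le2|D_n|\qquad\text{if all }|U_j|\ge2 .
\end{equation}
The same notation is used for other sequences in place of $(U_j)$.

\subsection{Good and tame vertices}
Let $\mathcal G_0$ be the set of all vertices. Let $\mathcal G_{k+1}$ consist of those $x$ for which $x$ and each child of $x$ have at least three children in $\mathcal G_k$. These sets decrease, and we call the vertices in their intersection \emph{good}. A vertex with at least three good children is called \emph{tame}. Thus a vertex is good if and only if it and all its children are tame. Both properties depend only on the forward tree. A rooted tree is called good or tame if its root is.

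\begin{lemma}\label{l:good}
Let $\vartheta=e^{-d/3}$. Then $\PP(o\text{ is not tame})\le\vartheta$ and $\PP(o\text{ is not good})\le(1+d)\vartheta$. Almost surely, every connected set of vertices that are not good is finite.
\end{lemma}
\begin{proof}
If $\PP(o\in\mathcal G_k)\ge1/2$, then $o$ has fewer than three children in $\mathcal G_k$ with probability at most $\vartheta$. So $\PP(o\notin\mathcal G_{k+1})\le(1+d)\vartheta\le 1/2$, and the two bounds follow by induction. On a path, $x_j$ is good whenever $\tau_j$ and $\tau_{j+1}$ are good. By \eqref{e:path}, the expected number of paths of length $2n$ from $o$ without a good vertex is at most $d^{2n}(2(1+d)\vartheta)^n$, which tends to zero. The same applies to every forward tree.
\end{proof}

There are three types of vertices: good, tame but not good, and not tame. The type of a vertex is determined by the types of its children. Given these types, the forward trees of the children are independent. Let $\rho$ be the law of $\Gm_o$ given that $o$ is good, and let $\rho'$ be its law given that $o$ is tame but not good.

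Given that $o$ is good, the number $N$ of its good children is Poisson with mean $d'=d\,\PP(o\text{ is good})$, conditioned on $N\ge3$. The number $N'$ of its other children is independent of $N$, and $\EE(N+N')\le2d$. Singling out the first two good children, we write
\begin{equation}\label{e:rde}
Y_o=W+\Gm_1+\Gm_2,\qquad\text{so that}\qquad\rho=\iota(\omega*\rho*\rho).
\end{equation}
Here $W,\Gm_1,\Gm_2$ are independent with laws $\omega,\rho,\rho$, and $\iota$ acts by push-forward. The same decomposition of $Y_o$, with a different law of $W$, holds given that $o$ is tame but not good. We put
\[
\phi(t)=\int e^{itw}\rho(dw)\quad(t\ge0),\qquad K(z)=1+\|\phi\|^2,
\]
where $\|\cdot\|$ is the norm of $L^2(0,\infty)$. The number $K(z)$ replaces the supremum of a single site density.

\begin{lemma}\label{l:K}
For $w\in\h$ we have $|\EE(w+\Gm_1+\Gm_2)^{-1}|\le K(z)$. For $\Im w\ge0$, $\delta>0$ and $0<s<1$,
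\[
\PP(o\text{ tame},\ |Y_o+w|\le\delta)\le4K(z)\delta,\qquad\EE\big[|Y_o+w|^{-s};\,o\text{ tame}\big]\le\frac{4K(z)}{1-s}.
\]
\end{lemma}
\begin{proof}
The first bound follows from $-1/\zeta=i\int_0^\infty e^{it\zeta}dt$ for $\zeta\in\h$. It implies the second, because $\Im(-1/(\zeta+i\delta))\ge1/(4\delta)$ for $\zeta\in\h$ with $|\zeta|\le\delta$. Integrating the second bound gives the third.
\end{proof}

\subsection{A Wegner estimate and the boundary values}

\begin{prop}[Wegner estimate]\label{p:wegner}
The function $K$ is bounded on every bounded subset of $\h$ whose closure does not contain $0$.
\end{prop}

\begin{thm}\label{green}
There are $E_*=d+1+O(1/d)$ and $c=c(d)>0$ such that, with $E_\pm=E_*\pm e^{-d}$, the following holds.
\begin{itemize}
\item[(a)] For almost every $E\in[-E_-,E_-]$ we have $\Im\Gm_o(E+i0)>0$ almost surely on the event that $\T$ is infinite.
\item[(b)] For almost every $E$ with $|E|>E_+$ we have almost surely
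\begin{equation}\label{e:loc}
\liminf_{k\to\infty}\sum_xe^{c|x|}|G(o,x;E+i/k)|<\infty.
\end{equation}
\end{itemize}
\end{thm}

\subsection{Strategy of the proof}
For $E$ of order $d$, a typical vertex has $Y_x\approx E-d/E$. So $\sum_{|x|=n}|G(o,x)|$ should behave like $(d/(E-d/E))^n$, which changes from growth to decay near $E=d+1$. The work consists in controlling the rare vertices where $Y_x$ is far from its typical value.

In Section~\ref{s:wegner} we show that $\phi$ is small at high frequencies, and that this implies the \emph{Wegner estimate}. The definition of a good vertex is made for this purpose. A finite subtree may have a pole at $E$, and then $\Gm$ vanishes at its parent. But the children of a good vertex are tame, so their Green functions are large only with small probability.

Section~\ref{s:large} contains the \emph{large energy estimate}. For $|z|\ge d/20$, if atypical vertices are rare, then $K(z)$ is not too large. This in turn shows that they are even rarer, and a continuity argument in $z$ closes the loop. We then define $E_*$ by comparison with a tree of bounded degree.

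Below $E_*$ we use the \emph{resonance estimate} of Section~\ref{s:res}. The bound $d^n\EE\|M_n\|^{-2}\le1$ always holds. If the boundary values are real, it improves to $d^n\EE\|M_n\|^{-1}\le1$, which is false for $|E|\le E_-$. Above $E_*$ we cut each path at tame vertices around the atypical ones. This gives the \emph{fractional moment estimate} of Section~\ref{s:fm}.

\section{The Wegner estimate}\label{s:wegner}

\subsection{Two auxiliary lemmas}
The first lemma turns decay of $\phi$ into a bound on $K$.

\begin{lemma}\label{l:L2}
We have $\|\phi\|\le(|z|+2d/\eta)/\sqrt{2\eta}$. If $|\phi(t)|^2\le\frac12(|z|+2d)^{-1}$ for all $t\ge t_0$, then $\|\phi\|^2\le4(|z|+2d)^2t_0$.
\end{lemma}
\begin{proof}
For $u\in\h$ let $e_u(t)=e^{itu}$. Then $\int_0^\infty e_u\overline{e_v}\,dt=i/(u-\bar v)$. In particular $\|e_{\Gm_o}\|\le|Y_o|/\sqrt{2\eta}$, which gives the first bound. Writing a dot for $d/dt$, we also get
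\[
\langle e_{\iota u},e_{\iota v}\rangle=\langle\dot e_u,\dot e_v\rangle,\qquad\langle\dot e_{\iota u},\dot e_{\iota v}\rangle=\langle e_u,e_v\rangle .
\]
Let $\psi,\phi_1,\psi_1$ be defined like $\phi$, with $\iota\rho,\rho',\iota\rho'$ in place of $\rho$. Integration of these identities yields
\[
\|\phi\|=\|\dot\psi\|,\qquad\|\dot\phi\|=\|\psi\|,\qquad\|\dot\phi_1\|=\|\psi_1\|.
\]
A tame vertex has three good children, so $|\psi|,|\psi_1|\le|\phi|^3$. Moreover $\psi=e_z\,\EE[\phi^N\phi_1^{N'}]$. Therefore
\[
\|\phi\|\le|z|\,\|\psi\|+\EE N\,\|\dot\phi\|+\EE N'\,\|\dot\phi_1\|\le(|z|+2d)\|\phi^3\|\le(|z|+2d)\sqrt{t_0}+\tfrac12\|\phi\|.\qedhere
\]
\end{proof}

The second lemma approximates a solution of \eqref{e:rde} by the stationary measure of a random walk with steps in a prescribed set. We write $|m|$ for the total variation of a measure $m$.

\begin{lemma}\label{l:trunc}
Let $\rho,\omega$ be probability measures on $\h$, or atomless probability measures on $\R$, with $\rho=\iota(\omega*\rho*\rho)$. Let $B$ be a Borel set with $(\omega*\rho)(B)\ge1-\eps$, where $\eps\le1/8$. Then there are probability measures $\sigma$ and $\theta$ with
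\[
(1-4\eps)\sigma\le\rho,\qquad\theta\le2(\omega*\rho)|_B,\qquad\sigma=\iota(\theta*\sigma).
\]
In particular, $|\rho-\sigma|\le8\eps$.
\end{lemma}
\begin{proof}
The measures $m$ with $0\le m\le\rho$ and $|m|\ge1-4\eps$, identified with their densities, form a convex and weakly compact subset of $L^2(\rho)$. Put
\[
\theta_m=\big(\omega*(2\rho-m)\big)\big|_B,\qquad\Psi(m)=\iota(\theta_m*m).
\]
Since $m*(2\rho-m)=\rho*\rho-(\rho-m)^{*2}$, we have $\Psi(m)\le\rho$ and $|\Psi(m)|\ge1-16\eps^2-2\eps\ge1-4\eps$. The map $\Psi$ is weakly continuous, because tensor products of weakly convergent sequences converge weakly. By the Schauder--Tychonoff theorem it has a fixed point $m$. Then $|\theta_m|=1$, and we take $\sigma=m/|m|$ and $\theta=\theta_m$.
\end{proof}

Let $u_1,u_2,\dots$ be independent with law $\theta$, and let $M_j=g_{u_1}\cdots g_{u_j}$. For bounded $F$ the integrals $\int F\circ M_j\,d\sigma$ form a bounded martingale. So for every finite stopping time $\tau$,
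\begin{equation}\label{e:stop}
\sigma=\EE\,[M_\tau\sigma].
\end{equation}

\subsection{Absence of atoms}
Let $\kappa_w$ be the Cauchy distribution with density $\pi^{-1}\Im w\,|x-w|^{-2}$ on $\R$. Then $\kappa_w*\kappa_{w'}=\kappa_{w+w'}$, $\iota\kappa_w=\kappa_{\iota w}$, and $\int e^{itx}\kappa_w(dx)=e^{itw}$ for $t\ge0$. Thus replacing each law $m$ on $\h$ by the law $\int\kappa_w\,m(dw)$ on $\R$ preserves the recursion and the function $\phi$.

For the rest of this section fix a sequence $z_n\to E\in\R\setminus\{0\}$. Let $\rho_n,\rho_n',\omega_n,\nu_n$ be the laws on $\R$ obtained in this way at $z=z_n$ from $\rho,\rho',\omega$ and from the unconditioned law of $\Gm_o$. With $\CP(m)=e^{-|m|}\sum_jm^{*j}/j!$ we have
\[
\iota\nu_n=\kappa_{z_n}*\CP(d\nu_n).
\]
After passing to a subsequence, $\rho_n,\rho_n',\nu_n$ converge weakly on the circle $\widehat\R=\R\cup\{\infty\}$. We call the limits $\rho_\infty,\rho'_\infty,\nu$.

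\begin{lemma}\label{l:atoms}
The measure $\rho_\infty$ has no atoms on $\widehat\R$, and the sequence $(\omega_n)$ is tight on $\R$.
\end{lemma}
\begin{proof}
We use repeatedly that on $\R$ the convolution of a weakly convergent sequence with a bounded, vaguely convergent one converges vaguely to the convolution of the limits.

\emph{Step 1: The limit equation.} Let $b=\nu(\{\infty\})$ and $\lambda=(\iota\nu)|_\R$. Write $\nu_n=\nu_n^1+\nu_n^2$, where $\nu_n^1\to\nu|_\R$ weakly on $\R$ and $|\nu_n^2|\to b$. Let $\zeta$ be a vague limit point of $\kappa_{z_n}*\CP(d\nu_n^2)$. Then
\[
\lambda=\zeta*\CP(d\nu|_\R),\qquad\zeta\ge e^{-db}\delta_E .
\]
Let $c$ be the mass of the continuous part of $\nu$. Let $m$ be the atomic part of $\nu$ on $\R\setminus\{0\}$, plus $b\delta_0$. Atoms at $0$ do not affect $\CP$, so the atomic parts satisfy
\begin{equation}\label{e:at}
\lambda^{\rm at}=e^{-dc}\,\zeta^{\rm at}*\CP(dm).
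\end{equation}
The measures $\lambda^{\rm at}$ and $m$ have the same list of atom masses; let $\alpha$ be their total mass. Since $\lambda$ has an atom at $E\ne0$, the measure $m$ has an atom different from $0$. By \eqref{e:at}, both measures then have infinitely many atoms.

\emph{Step 2: $d\alpha\le1$.} Suppose that $d\alpha>1$. Let $m_F$ be the restriction of $m$ to a finite set $F$, let $k\ge1$, and put $m'=m-m_F+m_F/k$. For $1\le j\le k$,
\[
m^{*j}\ge m_F^{*j}+j\,m_F^{*(j-1)}*(m-m_F)\ge j\,m_F^{*(j-1)}*m'.
\]
Inserting this into \eqref{e:at} gives $\lambda^{\rm at}\ge\xi*m'$, with an atomic measure $\xi$ whose mass tends to $d\alpha$ as $F$ and $k$ increase. Fix $F$ and $k$ such that $|\xi|>1$.

The functional $\mathcal N_\eps(m)=\sum_x\min(1,m(\{x\})/\eps)$ is finite, monotone, concave and translation invariant. The measure $\xi*m'$ is an average of translates of $|\xi|m'$. Hence, for all small $\eps$,
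\[
\mathcal N_\eps(m)=\mathcal N_\eps(\lambda^{\rm at})\ge\mathcal N_{\eps/|\xi|}(m')=\mathcal N_{\eps/|\xi|}(m).
\]
The last equality holds because $m'$ arises from $m$ by rescaling finitely many atoms. So $\mathcal N_\eps(m)$ stays bounded as $\eps\to0$. Then $m$ has finitely many atoms, which contradicts Step~1.

\emph{Step 3: Conclusion.} We have $b\le\alpha\le1/d$, so $c+\alpha=|\lambda|\ge e^{-db}\ge1/e$. By \eqref{e:at}, $\alpha\le e^{-dc}\le e^{1-d/e}$. Also $\nu(\{0\})=1-|\lambda|\le d\alpha$. Let $\gamma$ be the total mass of the atoms of $\rho_\infty$. Since $\rho_\infty\le2\nu$, we obtain $\gamma\le2(1+d)e^{1-d/e}$.

Write $\rho_n=\rho_n^1+\rho_n^2$, where $\rho^1_n$ converges weakly to the continuous part of $\rho_\infty$ and $|\rho_n^2|\to\gamma$. For arbitrary probability measures $\chi_n$ on $\R$, the vague limit points of $\chi_n*\rho_n^1$ have no atoms. So those of $\chi_n*\rho_n*\rho_n$ have atomic mass at most $\gamma^2$. By the decomposition \eqref{e:rde}, this applies to $\iota\rho_n$ and to $\iota\rho_n'$. Thus $\rho_\infty$ and $\rho'_\infty$ each have atomic mass at most $\gamma^2$ on $\widehat\R\setminus\{0\}$.

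Finally, $\iota\rho_n$ is the convolution of $\kappa_{z_n}$ with the law of a sum of $N+N'$ variables with laws $\rho_n$ or $\rho'_n$. Such a sum escapes to infinity only if one of its terms does, so $\rho_\infty(\{0\})\le2d\gamma^2$. Altogether $\gamma\le(1+2d)\gamma^2$, and therefore $\gamma=0$. In particular $(\rho_n)$ and $(\rho_n')$ are tight on $\R$, and so is $(\omega_n)$.
\end{proof}

\subsection{Decay of the Fourier transform}
It is convenient to allow M\"obius maps as phases. For a nonzero real row vector $v=(v_1,v_2)$ and an atomless probability measure $\sigma$ on $\R$ let
\[
f_v(x)=\frac{v_2x-v_1}{|v|^2(v_1x+v_2)},\qquad\Phi_\sigma(v)=\Big|\int e^{if_v}d\sigma\Big| .
\]
Then $f_v'(x)=(v_1x+v_2)^{-2}$. Any matrix in $SL_2(\R)$ with second row $v$ acts as $f_v$ plus a constant. Hence $\Phi_{M\sigma}(v)=\Phi_\sigma(vM)$ for $M\in SL_2(\R)$. At $z=z_n$ we have $|\phi(t)|=\Phi_{\rho_n}(0,t^{-1/2})$.

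We need Furstenberg's theorem in the following form \cite[Part~A, Chapter~II]{BL}. If the $u_j$ are independent, identically distributed, real, bounded and not constant, then $|vg_{u_1}\cdots g_{u_j}|\to\infty$ almost surely for every $v\ne0$.

\begin{lemma}\label{l:decay}
The number $\beta=\limsup_{n\to\infty,\,v\to0}\Phi_{\rho_n}(v)$ is zero.
\end{lemma}
\begin{proof}
Let $0<\eps\le1/8$. By tightness, Lemma~\ref{l:trunc} applies to all pairs $\rho_n,\omega_n$ with one interval $B=[-r,r]$. It yields measures $\sigma_n\le2\rho_n$ and random walks $M_j$ with atomless step distributions. Each step changes $|vM_j|$ by a factor of at most $r+1$.

\emph{Step 1: $\beta<1$.} For $|v|<1$ stop the walk when $|vM_j|\ge1$ for the first time. By \eqref{e:stop},
\[
\Phi_{\sigma_n}(v)\le\sup\{\Phi_{\sigma_n}(v'):1\le|v'|\le r+1\}.
\]
If $\sigma_n\to\sigma$ and $v_n'\to v'\neq0$ along a subsequence, then $\sigma$ has no atoms by Lemma~\ref{l:atoms}, and so $\Phi_{\sigma_n}(v_n')\to\Phi_\sigma(v')<1$. Thus the supremum stays away from $1$ as $n\to\infty$. Since $\rho_n\ge\sigma_n/2$, we get $\beta<1$.

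\emph{Step 2: $\beta\le\beta^2$.} Let $n\to\infty$ and $\delta=|v|\to0$. We write $O_\PP$ for bounds in probability in this limit. By Lemma~\ref{l:atoms}, if the law of $X$ is at most $4\rho_n$ or at most $4\iota\rho_n$, then
\begin{equation}\label{e:generic}
|a_1X+a_2|^{\pm1}=O_\PP(1)\quad\text{uniformly over unit vectors }(a_1,a_2).
\end{equation}
Let $f=f_v\circ\iota$, so that $f'(y)=\delta^{-2}(a_1y+a_2)^{-2}$ for a unit vector $(a_1,a_2)$. By \eqref{e:rde},
\[
\Phi_{\rho_n}(v)\le|\EE e^{if(Y)}|+16\eps,\qquad Y=W+X_1+X_2,
\]
where $W,X_1,X_2$ are independent with laws $\omega_n,\sigma_n,\sigma_n$.

Stop two independent copies of the walk when the second row first has length at least $\delta^{-2/3}$. Call the resulting matrices $L_1,L_2$ and their second rows $v^1,v^2$. By \eqref{e:stop} we may write $X_j=L_j(\xi_j)$, with independent $\xi_j$ of law $\sigma_n$. Take further independent copies $\xi_j'$, and put $X_j'=L_j(\xi_j')$ and $Y'=W+X_1'+X_2'$. By \eqref{e:generic},
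\[
X_j-X_j'=\frac{\xi_j-\xi_j'}{(v^j_1\xi_j+v^j_2)(v^j_1\xi_j'+v^j_2)}=O_\PP(\delta^{4/3}).
\]
With $t=f'(Y')$, Taylor's formula and \eqref{e:generic} give
\[
f(Y)=f(Y')+t\,(X_1-X_1'+X_2-X_2')+O_\PP(\delta^{2/3}).
\]
We integrate over $\xi_1,\xi_2$, keeping all other variables fixed, and obtain
\[
|\EE e^{if(Y)}|\le\EE\big[\Phi_{\sigma_n}(t^{-1/2}v^1)\,\Phi_{\sigma_n}(t^{-1/2}v^2)\big]+o(1).
\]
Here $|t^{-1/2}v^j|=O_\PP(\delta^{1/3})$. Hence $\beta\le(\beta+8\eps)^2+16\eps$. Letting $\eps\to0$ gives $\beta\le\beta^2$, and so $\beta=0$ by Step~1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:wegner}]
Otherwise $K(z_n)\to\infty$ along a sequence with a nonzero limit. The limit is real by the first bound of Lemma~\ref{l:L2}. By Lemma~\ref{l:decay}, the hypothesis of the second bound holds along a subsequence with a fixed $t_0$. This is a contradiction.
\end{proof}

\section{The large energy estimate}\label{s:large}

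In this section $z\in\h$ and $R=|z|\ge d/20$. The constants $C$ and those implied by $O(\cdot)$ are absolute. We call a vertex $x$, or its forward tree, \emph{regular} if $|Y_x-z|\le R^{1/4}$. In that case $\Gm_x=-z^{-1}(1+O(R^{-3/4}))$ and $|\Gm_x|\le2/R$. Let $q=q(z)$ be the probability that $o$ is irregular.

\begin{prop}[Large energy estimate]\label{p:large}
We have $q(z)\le\exp(-R^{6/5})$ and $K(z)\le\exp(C\log^2R)$.
\end{prop}

\subsection{An explicit Wegner estimate}

\begin{lemma}\label{l:explicit}
If $q(z)\le e^{-R}$, then $K(z)\le\exp(C\log^2R)$.
\end{lemma}
\begin{proof}
Let $n=\lceil6\log_2R\rceil$ and $t_0=R^{2n+3}$. By Lemma~\ref{l:L2} it suffices to prove $|\phi(t)|\le R^{-2/3}$ for $t\ge t_0$.

\emph{Step 1: Reduction to frequencies near $t_0$.} The measure $\omega*\rho$ is the law of $Y_o-\Gm_1$ given that $o$ is good. So it gives mass at least $1-4q$ to $B=\{|u-z|\le2R^{1/4}\}$. Apply Lemma~\ref{l:trunc}, and stop the walk at the first $j\ge0$ with $t|D_j|^{-2}\le t_0$. By \eqref{e:large}, the ratios $|D_j/D_{j-1}|$ equal $R+O(R^{1/4})$. By \eqref{e:stop},
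\[
|\phi(t)|\le64q+\sup_f\Big|\int e^{if}d\rho\Big|,
\]
where $f(w)=tM_j(w)$ runs over the stopped products. Each such $f$ maps $\h$ into $\h$. With $\gamma=tD_j^{-2}$ it satisfies
\begin{equation}\label{e:lin}
f(w')-f(w)=\gamma\,(w'-w)(1+O(R^{-2}))\quad\text{for }|w|,|w'|\le\tfrac2R,\qquad\frac{t_0}{2R^2}\le|\gamma|\le t_0 .
\end{equation}

\emph{Step 2: Adding a subtree.} Condition on $o$ being good. The first two good children, their first two good children, and so on, form a binary tree. Choose one of its $2^n$ vertices at depth $n$ uniformly at random, and let $x_0,\dots,x_n$ be the path to it. Attach to $x_n$ a new child $y$ with an independent good forward tree. We mark quantities in the new tree by a tilde.

The law of $N+1$ has density $h(N)=(N/d')\mathbf 1_{N\ge4}$ with respect to the law of $N$, and $\EE h(N)^2\le C$. So the law of the new tree, up to isomorphism, is obtained from the old one by the density $2^{-n}\sum_xh(N_x)$. The sum runs over the $2^n$ vertices, whose numbers $N_x$ of good children are independent. Hence
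\[
|\EE e^{if(\tilde\Gm_o)}-\EE e^{if(\Gm_o)}|\le C2^{-n/2}\le CR^{-3}.
\]
With probability at least $1-2(n+2)q$, the vertex $y$ is regular and $x_0,\dots,x_n$ are regular in the old tree. Then $|\tilde Y_{x_j}-Y_{x_j}|\le2/R$ for all $j$, by induction from $j=n$. Moreover, \eqref{e:rec} gives
\[
\tilde\Gm_o-\Gm_o=\Gm_y\prod_{j=0}^n\Gm_{x_j}\tilde\Gm_{x_j}=-z^{-2n-3}\big(1+O(nR^{-3/4})\big).
\]
Put $\delta=-\gamma z^{-2n-3}$, so that $\frac12R^{-2}\le|\delta|\le1$. By \eqref{e:lin},
\[
|\EE e^{if(\tilde\Gm_o)}-e^{i\delta}\,\EE e^{if(\Gm_o)}|\le C|\delta|nR^{-3/4}+Cnq .
\]
Since $|e^{i\delta}-1|\ge|\delta|/4$, the two estimates give $|\int e^{if}d\rho|\le CnR^{-3/4}$. Together with Step~1 this proves $|\phi(t)|\le R^{-2/3}$.
\end{proof}

\subsection{Proof of the large energy estimate}

\begin{proof}[Proof of Proposition~\ref{p:large}]
Let $q'=\PP(|Y_o-z|\ge\frac34R^{1/4})\ge q$. We claim that
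\begin{equation}\label{e:gap}
q\le e^{-R}\quad\text{implies}\quad q'\le\exp(-R^{6/5}).
\end{equation}
Call a vertex \emph{exceptional} if it has more than $R^{5/4}/4$ children or at least two irregular children. This has probability at most $\exp(-R^{5/4})+d^2q^2$. At any other vertex $x$, the regular children contribute at most $\frac12R^{1/4}$ to $|Y_x-z|$. If in addition $|Y_x-z|\ge\frac34R^{1/4}$, then $x$ has exactly one irregular child.

Let $k=\lceil\log^2R\rceil$ and suppose that $|Y_o-z|\ge\frac34R^{1/4}$. Follow the irregular children $o=x_0,x_1,\dots$ until one of two things happens:
\begin{itemize}
\item[(i)] $x_m$ is exceptional;
\item[(ii)] $m\ge k$, $x_m$ is not exceptional, and the tree $\tau_m=\T_{x_m}\setminus\T_{x_{m+1}}$ is tame.
\end{itemize}
In both cases none of the trees $\tau_j$ with $k\le j<m$ is tame. We use \eqref{e:path} and $d\vartheta\le1/2$. They show that the procedure stops almost surely, and that (i) has probability at most $4d^k(\exp(-R^{5/4})+d^2q^2)$.

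In case (ii) let $U_j=Y_{x_j}-\Gm_{x_{j+1}}$, so that $|U_j-z|\le\frac12R^{1/4}$ for $j\le m$. Then $|\Gm_{x_1}|\ge\frac14R^{1/4}$, hence $|Y_{x_1}|\le1$. Also $Y_{x_{j+1}}=1/(U_j-Y_{x_j})$. Define $w_1=0$ and $w_{j+1}=-1/(U_j+w_j)$, so that $\Im w_j\ge0$. By induction $|Y_{x_j}|\le1$, $|w_j|\le1$ and $|Y_{x_j}+w_j|\le(4/R^2)^{j-1}$. In particular,
\[
|U_m+\Gm_{x_{m+1}}+w_m|\le(4/R^2)^{k-1}.
\]
We apply \eqref{e:path} to the path ending at the irregular vertex $x_{m+1}$, and average over the tame tree $\tau_m$ by Lemma~\ref{l:K}. Thus (ii) has probability at most
\[
\sum_{m\ge k}d^{m+1}\vartheta^{m-k}\,q\cdot4K(z)(4/R^2)^{k-1}\le8d^2K(z)(80/R)^{k-1}q .
\]
If $q\le e^{-R}$, this is at most $q/4$ by Lemma~\ref{l:explicit}. Since $d^k\le\exp(C\log^3R)$, the probability of (i) is then at most $\frac12\exp(-R^{6/5})+q/4$. As $q\le q'$, we obtain \eqref{e:gap}.

The region $\{z\in\h:|z|\ge d/20\}$ is connected, and $Y_o$ is continuous on it. The subset where $q(z)\le e^{-|z|}$ is closed by Fatou's lemma. It is open by \eqref{e:gap}, because $\limsup_{z'\to z}q(z')\le q'(z)$. It contains $z=iR$, where $|\Gm_x|\le1/R$ for all $x$ and hence $q\le\exp(-R^{5/4})$. So it is the whole region, and the proposition follows from \eqref{e:gap} and Lemma~\ref{l:explicit}.
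\end{proof}

\subsection{The critical energy}
Let $A_n(z)=\EE[\,|D_n|^{-1};\ \T^1,\dots,\T^n\text{ regular}\,]$.

\begin{prop}\label{p:crit}
There is $E_*=d+1+O(1/d)$ such that, with $E_\pm=E_*\pm e^{-d}$, for all $n\ge0$ and $0<\eta\le e^{-3d}$,
\begin{align*}
d^nA_n(E+i\eta)&\ge\tfrac12(1+e^{-2d})^n&&\text{if }d/20\le E\le E_-,\\
d^nA_n(E+i\eta)&\le(1-e^{-2d})^n&&\text{if }E\ge E_+.
\end{align*}
\end{prop}
\begin{proof}
For $E\ge2d$ the second bound follows from $|D_n|\ge(R-2R^{1/4})^n$. So let $d/20\le E\le2d$.

\emph{Step 1: A tree of bounded degree.} Prune $\T$ by keeping only the first $\lfloor d^{5/4}\rfloor$ children of each vertex. On the pruned tree, iterate the equation $\hat Y_x=E-\sum_{y}1/\hat Y_y$ starting from the constant $E$. The iterates decrease to a solution with $E-2d^{5/4}/E\le\hat Y_x\le E$, and $\hat Y_x/E$ is nondecreasing in $E$. Define $\hat U_j$ and $\hat D_n$ from the pruned trees $\T^j$ in the same way as before, and let $\hat A_n=\EE\,\hat D_n^{-1}$.

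The ratios $\hat D_j/\hat D_{j-1}$ lie in $[\hat U_j-2/E,\hat U_j]$. Divided by $E$, they are nondecreasing in $E$. Also
\[
\hat D_{n+m}=\hat D_n\hat D_{[n+1,n+m]}-\hat D_{n-1}\hat D_{[n+2,n+m]},
\]
so $\hat A_n\hat A_m\le\hat A_{n+m}\le2\hat A_n\hat A_m$. Hence $\Lambda(E)=d\lim_n\hat A_n^{1/n}$ exists, $E\Lambda(E)$ is nonincreasing, and
\[
\tfrac12\Lambda^n\le d^n\hat A_n\le\Lambda^n,\qquad d\,\EE\,\hat Y_o^{-1}\le\Lambda\le d\,\EE(\hat Y_o-2/E)^{-1}.
\]
Let $S=E-\hat Y_o$. Since $0\le S\le2|S_o|/E$, we have $\EE S^2=O(1)$, and so $\EE\,\hat Y_o^{-1}=E^{-1}+E^{-2}\EE S+O(d^{-3})$. Inserting this into the equation for $\hat Y_o$ gives $\EE S=d/E+O(1/d)$. Therefore
\[
\Lambda(E)=\frac dE+\frac{d^2}{E^3}+O(d^{-2}).
\]
It follows that $E_*=\sup\{E:\Lambda(E)\ge1\}$ equals $d+1+O(1/d)$. By monotonicity,
\begin{equation}\label{e:mono}
\Lambda(E)\ge E_*/E\ \text{ for }E<E_*,\qquad\Lambda(E)\le E_*/E\ \text{ for }E>E_*.
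\end{equation}

\emph{Step 2: Comparison.} Let $\Delta=\EE[|Y_o-\hat Y_o|;\,o\text{ regular}]$. Except on an event of probability at most $dq+\exp(-d^{5/4})$, all children of $o$ are regular and none is pruned. Subtracting the two recursions gives
\[
\Delta\le\eta+4dR^{-2}\Delta+R\big(dq+\exp(-d^{5/4})\big).
\]
So $\Delta\le3e^{-3d}$ by Proposition~\ref{p:large}.

If all diagonal entries lie in the disc $|u-z|\le R/4$, then $\log|D_n|$ is Lipschitz in each of them with constant $2/R$. Indeed, the derivative of $\log D_n$ with respect to the $j$-th entry is $J_{[1,n]}^{-1}(j,j)$. Now replace $U_j$ by $\hat U_j$ and drop the condition that $\T^j$ is regular, for one $j$ at a time. Each replacement changes the expectation by a factor $1+O(q+\Delta)$. Thus $A_n=\hat A_n(1+O(e^{-3d}))^n$, and \eqref{e:mono} gives both bounds.
\end{proof}

\section{The resonance estimate}\label{s:res}

\begin{lemma}\label{l:ward}
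For all $z\in\h$ and $n\ge1$ we have $d^n\,\EE\|M_n\|^{-2}\le1$.
\end{lemma}
\begin{proof}
Taking imaginary parts in \eqref{e:rec} $n$ times gives
\[
\Im\Gm_o\ge\sum_{|x|=n}|\Gm_{x_0}\cdots\Gm_{x_{n-1}}|^2\,\Im\Gm_x .
\]
Let $M^x$ be the product of the matrices $g_u$ belonging to $\tau_0,\dots,\tau_{n-1}$. It maps $(\Gm_x,1)^\top$ to $Y_{x_0}\cdots Y_{x_{n-1}}(\Gm_o,1)^\top$. Hence the bounded positive function $h(w)=\Im w/(1+|w|^2)$ satisfies
\[
h(\Gm_o)\ge\sum_{|x|=n}\|M^x\|^{-2}h(\Gm_x).
\]
Take expectations by \eqref{e:path} and divide by $\EE h(\Gm_o)$.
\end{proof}

\begin{prop}[Resonance estimate]\label{p:res}
Let $U_1,U_2,\dots$ be independent real random variables with a common law that dominates a positive multiple of Lebesgue measure on $[-3,3]$. If $d^n\EE\|M_n\|^{-2}\le1$ for all $n$, then $d^n\EE\|M_n\|^{-1}\le1$ for all $n$.
\end{prop}
\begin{proof}
Let $L\ge1$, and let $A,B\in SL_2(\R)$ have norms in $[L,2L)$. We claim that
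\begin{equation}\label{e:conn}
\EE\|AM_3B\|^{-2}\ge cL^{-2},
\end{equation}
where $c>0$ depends only on the law of $U_1$. Identify $w\in\widehat\R$ with the line through $(w,1)^\top$. Let $\xi$ be a line that is contracted most by $A$. Let $\zeta$ be the image under $B$ of a line that is expanded most by $B$.

For all $U_3$ in one of the intervals $[1,2]$ and $[-2,-1]$ we have $|g_{U_3}(\zeta)|\le1$. Likewise, for all $U_1$ in one of these intervals we have $|g_{U_1}^{-1}(\xi)|\ge1$. Then
\[
u=-1/g_{U_1}^{-1}(\xi)-g_{U_3}(\zeta)\in[-2,2],
\]
and $M_3(\zeta)=\xi$ if $U_2=u$. In this case the singular value decompositions of $A$ and $B$ show that $\|AM_3B\|\le C$. Changing $U_2$ by at most $L^{-2}$ changes $AM_3B$ by a bounded amount. This proves \eqref{e:conn}.

Apply \eqref{e:conn} to the product of the first $n$ factors and the product of the last $n$ factors of $M_{2n+3}$. We get
\[
cL^{-2}\,\PP(L\le\|M_n\|<2L)^2\le d^{-2n-3}.
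\]
So each dyadic range of $\|M_n\|$ contributes at most a constant to $a_n=d^n\EE\|M_n\|^{-1}$. The range $\|M_n\|\ge d^n$ contributes at most $1$. Hence $a_n=O(n)$ as $n\to\infty$. Since the norm is submultiplicative, $a_n^k\le a_{nk}$ for all $k$, and therefore $a_n\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}(a)]
Let $0<E\le E_-$ be such that $\Gm_o(E+i0)$ almost surely exists and is finite and nonzero. Almost every $E$ has this property. All quantities below are boundary values at $E$. By \eqref{e:rec}, $\Gm_o$ is real if and only if $\Gm_y$ is real for all children $y$. So $p=\PP(\Gm_o\in\R)$ solves $p=e^{d(p-1)}$, and $p$ is either $1$ or the extinction probability. Finite trees have real boundary values. It therefore suffices to exclude $p=1$.

Assume $p=1$, and let $\nu$ be the law of $\Gm_o$. By Proposition~\ref{p:wegner} and Fatou's lemma, the law of $\Gm_o$ given that $o$ is good has a density in $L^2(\R)$. The convolution of this density with itself is continuous. So $\nu^{*2}$ dominates a multiple of Lebesgue measure on some interval, and high convolution powers do so on arbitrarily long intervals.

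Moreover, $\nu$ charges both half lines. Indeed, if $\Gm_o$ had a fixed sign, then $Y_o=E+\sum_y\Gm_y$ would have the same sign with positive probability, contrary to $Y_o=-1/\Gm_o$. Further convolutions with $\nu$ can therefore move a long interval in either direction, in steps of fixed size. So some $\nu^{*k}$ dominates a multiple of Lebesgue measure on $[-E-3,-E+3]$. The law of $U_1$ is $\delta_E*\CP(d\nu)$, and Lemma~\ref{l:ward} extends to $\eta=0$ by bounded convergence. Thus Proposition~\ref{p:res} gives
\begin{equation}\label{e:one}
d^n\,\EE\|M_n\|^{-1}\le1\qquad\text{for all }n.
\end{equation}

\emph{Case 1: $d/20\le E\le E_-$.} By Proposition~\ref{p:crit}, \eqref{e:large} and bounded convergence, the left side of \eqref{e:one} is at least $\frac14(1+e^{-2d})^n$. This is a contradiction.

\emph{Case 2: $0<E<d/20$.} Since $\|g_u\|\le1+|u|$, the case $n=1$ of \eqref{e:one} gives $d\,\EE\min(|\Gm_o|,1)\le2$. So with probability at least $e^{-2}$ no child of $o$ has $|\Gm_y|>1$. Independently, with probability at least $1/2$, the sum of $|\Gm_y|$ over the children with $|\Gm_y|\le1$ is at most $4$. Hence
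\[
1\ge d\,\EE\frac1{1+|Y_o|}\ge\frac{d}{2e^2(E+5)}.
\]
This is false for large $d$, because $2e^2<15$.
\end{proof}

\section{The fractional moment estimate}\label{s:fm}

We first record a version of the two site bound of \cite{AM}.

\begin{lemma}\label{l:two}
Let $j\le a\le a'\le k$ and $0<s<1$. Given all trees other than $\T^a$ and $\T^{a'}$,
\[
\EE\big[\,|J_{[j,k]}^{-1}(a,a')|^s;\ \T^a,\T^{a'}\text{ tame}\big]\le\frac{20K(z)}{1-s}.
\]
\end{lemma}
\begin{proof}
For $a=a'$ use \eqref{e:cramer} and Lemma~\ref{l:K}. Otherwise the restriction of $J^{-1}=J_{[j,k]}^{-1}$ to $\{a,a'\}$ is the inverse of a Schur complement $\left(\begin{smallmatrix}u&\gamma\\\gamma&v\end{smallmatrix}\right)$, where $1/u=J_{[j,a'-1]}^{-1}(a,a)$. If $|\gamma|\le2\max(|u|,|v|)$, then $|J^{-1}(a,a')|$ is at most $2|J^{-1}(a,a)|$ or at most $2|J^{-1}(a',a')|$. If not, it is at most $4/(3|\gamma|)\le1/|u|$. Lemma~\ref{l:K} applies to each of these three terms.
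\end{proof}

\begin{prop}[Fractional moment estimate]\label{p:fm}
Let $s=1-e^{-3d}$ and $\lambda=d(1+e^{-3d})$. Let $I\subset[E_+,\infty)$ be an interval of length one, and put
\[
F_n=\int_I\EE\big[\,|D_{[0,n]}|^{-s};\ \T^0\text{ tame}\big]\,dE .
\]
Then $\sum_n\lambda^nF_n$ is bounded uniformly in $0<\eta\le e^{-3d}$.
\end{prop}
\begin{proof}
Let $\bar q$, $\bar K$ and $B_a$ be the suprema of $q$, of $20K/(1-s)$ and of $A_{\max(a-1,0)}^s$ over these values of $z$. Each $F_n$ is finite by \eqref{e:kolm}.

Let $j\in[1,n]$ be the first index for which $\T^j$ is irregular, with $j=n+1$ if there is none. Let $a<j$ be the last index for which $\T^a$ is tame. Let $a'\in(j,n)$ be the first index for which both $\T^{a'}$ and $\T^{a'+1}$ are tame, if there is one. For $1\le a\le a'$, formula \eqref{e:cramer} gives
\begin{equation}\label{e:fact}
|D_{[0,n]}|^{-1}=|J_{[0,n]}^{-1}(0,0)|\cdot|J_{[1,n]}^{-1}(a,a')|\cdot|D_{[1,a-1]}|^{-1}\cdot|D_{[a'+1,n]}|^{-1}.
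\end{equation}
For $a=0$ the first three factors are replaced by $|J^{-1}_{[0,n]}(0,a')|$.

Suppose first that $a'$ exists, and let $\ell=a'-a-1$. Fix $a,j,a'$ and keep only the following conditions:
\begin{itemize}
\item $\T^0,\T^a,\T^{a'},\T^{a'+1}$ are tame;
\item $\T^1,\dots,\T^{a-1}$ are regular and $\T^j$ is irregular;
\item no two consecutive trees with indices in $(a,j)$, or in $(j,a')$, are both tame.
\end{itemize}
The last condition involves at least $(\ell-3)/2$ disjoint pairs. So its probability is at most $r^{\ell-3}$, where $r=\sqrt{2\vartheta}$. Raise \eqref{e:fact} to the power $s$. By Lemma~\ref{l:two}, averaging first over $\T^0$ and then over $\T^a,\T^{a'}$ bounds the first two factors by $\bar K^2$. (For $a=0$ one average suffices.) The remaining factors and conditions are independent, and the third factor contributes at most $B_a$ by Jensen's inequality. There are $\ell$ choices of $j$. The contribution to $F_n$ is therefore at most
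\[
\bar K^2\bar q\sum_{a+\ell+2\le n}B_a\,\ell\,r^{\ell-3}F_{n-a-\ell-2}.
\]

If $a'$ does not exist, let $\ell=n-a$ and use \eqref{e:fact} with $a$ in place of $a'$. On the trees with index larger than $a$, keep only the condition that no two consecutive ones in $(a,j)$, or in $(j,n]$, are both tame. This condition does not depend on $E$. Up to sign, $D_{[a+1,n]}^{-1}$ is $1$ or a Green function of these trees joined along a path, so \eqref{e:kolm} applies to it. The contribution to $F_n$ is at most
\[
C_{I,s}\bar K^2\sum_{a+\ell=n}B_a(\ell+1)r^{\ell-3}.
\]

Proposition~\ref{p:crit} gives $\sum_a\lambda^aB_a\le e^{3d}$, because $\lambda\big((1-e^{-2d})/d\big)^s\le1-\frac12e^{-2d}$. Also $\sum_\ell(\ell+1)\lambda^{\ell+2}r^{\ell-3}\le e^d$. So every partial sum $S=\sum_{n\le m}\lambda^nF_n$ satisfies
\[
S\le\bar K^2e^{4d}(\bar q\,S+C_{I,s}).
\]
With $R=\inf I\ge d$, Proposition~\ref{p:large} gives
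\[
\bar K^2e^{4d}\bar q\le\exp(C\log^2R+10d-R^{6/5})\le\tfrac12 .
\]
Hence $S\le2\bar K^2e^{4d}C_{I,s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{green}(b)]
Let $e^{cs}=\lambda/d$. Join the root of $\T$ by an edge to the root $o'$ of an independent copy $\T^0$, and let $G'$ be the Green function of the resulting tree. By \eqref{e:path},
\[
\int_I\EE\Big[\Big(\sum_{x\in\T}e^{c|x|}|G'(o',x;E+i\eta)|\Big)^s;\ \T^0\text{ tame}\Big]dE\le\sum_n\lambda^nF_{n+1}.
\]
The right side is bounded as $\eta\to0$. By Fatou's lemma, the inner sum has a finite lower limit along $\eta=1/k$, for almost every $E\in I$ and almost surely on the event that $\T^0$ is tame. This event has positive probability and is independent of $\T$. Now $G'(o',x)=-G'(o',o')\,G(o,x)$, and $G'(o',o')$ has nonzero boundary values almost everywhere. This proves \eqref{e:loc}.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

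Theorem~\ref{green} holds for Lebesgue almost every energy. The next lemma transfers such statements to the spectral measures at tame vertices.

\begin{lemma}[Spectral averaging]\label{l:av}
Let $Z(\tau)\subset\R\setminus\{0\}$ depend measurably on a rooted tree $\tau$, and suppose that $Z(\T)$ is almost surely a Lebesgue null set. Then, almost surely on the event that $o$ is tame, $\mu_o(Z(\T_y))=0$ for every child $y$ of $o$.
\end{lemma}
\begin{proof}
Condition on the number and the types of the children, and fix $y$. There are two good children different from $y$. Condition also on the forward trees of all children except these two. Then $Z(\T_y)$ is a fixed null set, and $\Gm_o=-1/(w(z)+\Gm_1+\Gm_2)$ with a fixed function $w:\h\to\h$. By Lemma~\ref{l:K}, the Borel transform of the conditional expectation of $\mu_o$ is bounded by $K(z)$. By Proposition~\ref{p:wegner}, this measure is absolutely continuous on $\R\setminus\{0\}$.
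\end{proof}

Let $\mathcal K$ be the orthogonal complement of the sum of the cyclic subspaces of all $\delta_x$ with $x$ tame.

\begin{lemma}\label{l:rest}
Almost surely, $\mathcal K$ is contained in the closed span of the finitely supported eigenfunctions of $H$.
\end{lemma}
\begin{proof}
The vectors $f\in\mathcal K$ with bounded spectral support are dense in $\mathcal K$ and form an $H$-invariant space. For such $f$, both $f$ and $Hf$ vanish at all tame vertices. If $x$ is good, then $f$ vanishes at $x$ and at its children. Since $(Hf)(x)=0$, it also vanishes at the parent of $x$.

Let $X$ be a connected component of the set of vertices that are not good. By what we just showed, $H(\mathbf 1_Xf)=\mathbf 1_XHf$. By Lemma~\ref{l:good} the set $X$ is finite. So the functions $\mathbf 1_Xf$ form a finite dimensional invariant space, which is spanned by eigenfunctions. Finally $f=\sum_X\mathbf 1_Xf$.
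\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A tame vertex is still tame when it is taken as the root. By the remark after \eqref{e:path}, almost sure statements about a tame root therefore hold at all tame vertices.

(a) By Theorem~\ref{green}(a) and Fubini's theorem, if $\T$ is infinite then almost surely the absolutely continuous part of $\mu_o$ has a positive density almost everywhere on $[-E_-,E_-]$.

For infinite $\tau$ let $Z(\tau)$ be the set of nonzero $E$ in this interval where the Green function at the root has no boundary value in $\h$. For finite $\tau$ let $Z(\tau)=\emptyset$. Let $o$ be tame and let $y$ be a good child, so that $\T_y$ is infinite. Since $|\Gm_o|\le1/\Im\Gm_y$, the singular part of $\mu_o$ on $[-E_-,E_-]\setminus\{0\}$ is carried by $Z(\T_y)$. It vanishes by Lemma~\ref{l:av}. The same holds at every tame vertex, so the singular subspace for this set of energies lies in $\mathcal K$. Now (a) follows from Lemma~\ref{l:rest}.

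(b) Let $Z(\tau)$ be the set of $E$ with $|E|>E_+$ for which \eqref{e:loc} fails in $\tau$. Let $o$ be tame. By Theorem~\ref{green}(b) and Lemma~\ref{l:av}, for $\mu_o$-almost every $E$ with $|E|>E_+$, property \eqref{e:loc} holds in $\T_y$ for all children $y$. Fix such an $E$.

The spectral measure of $\T_y$ at its root integrates $|t-z|^{-2}$ to the squared $\ell^2$ norm of the Green function. By monotone convergence it therefore integrates $(t-E)^{-2}$. By \eqref{e:rec} and dominated convergence,
\[
Y_o(E+i\eta)=\alpha+i\eta(\beta+o(1))\qquad\text{with }\alpha\in\R\text{ and }1\le\beta<\infty .
\]
If $\alpha\ne0$, then $\Im\Gm_o(E+i0)=0$, and such energies form a $\mu_o$-null set. If $\alpha=0$, then $\mu_o(\{E\})=1/\beta>0$. Thus $\mu_o$ is pure point on $\{|E|>E_+\}$.

The projection of $\delta_o$ onto the eigenspace of such an $E$ is $\varphi=-\lim_{\eta\to0}i\eta\,G(\cdot,o;E+i\eta)$. On $\T_y$ it equals $-1/\beta$ times the limit of the Green function of $\T_y$. So $\sum_xe^{c|x|}|\varphi(x)|<\infty$ by \eqref{e:loc} and Fatou's lemma. The same holds at every tame vertex, and Lemma~\ref{l:rest} completes the proof of (b).

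For the last assertion let $I\subset\{|E|>E_+\}$ be an open interval. Suppose that $\mu_o(I)=0$ almost surely on the event that $o$ is tame. On that event $Y_o$ is then meromorphic across $I$ and has no zero in $I$. Eigenvalues of finite trees are dense in $\R$ \cite{Sa}. So there are two finite rooted trees whose Green functions have poles at two different points of $I$. Attach both to $o$. The root stays tame, and the law of the new tree is absolutely continuous with respect to that of $\T$. The new function $Y_o$ has two poles in $I$ and increases between consecutive poles, so it has a zero in $I$. This is a contradiction.

Hence, with positive probability, $o$ is tame and $\mu_o$ has an atom in $I$. By Lemma~\ref{l:av}, applied to the fixed set of nonzero algebraic numbers, this atom is almost surely at a transcendental energy. The eigenvalue of a finitely supported eigenfunction is algebraic, so the assertion follows.
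\end{proof}

\end{document}
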